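\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\KK}{\mathbb K}\newcommand{\GG}{\mathbb G}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}\newcommand{\cU}{\mathcal U}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Prob}{Prob}\DeclareMathOperator{\MA}{MA}
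\DeclareMathOperator{\vol}{\widehat{vol}}

\begin{document}
\title[Optimal spectral gaps]{Optimal spectral gaps for quasi-regular representations of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\GG$ be a simple algebraic group in characteristic zero and let $\eps>0$. We prove that every $k$-tuple outside one proper subvariety of $\GG^k$ meets Kesten's bound for the free group, up to $\eps$, in all quasi-regular representations whose isotropy group is not Zariski-dense. This gives the optimal rate of anti-concentration on subgroups. For the regular representation the argument covers every tuple in $\GL_d$, and shows that the spectral radius is Zariski upper semicontinuous. The proof studies Lyapunov exponents of reversible Markov chains at all places of a finitely generated field. It does not use the Height Gap theorem.
\end{abstract}
\maketitle

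\section{Introduction}

Let $S=(s_1,\dots,s_k)$, $k\ge2$, generate a group $\Gamma$, and let $\mu_S$ be the uniform measure on the $s_i^{\pm1}$. For $H\le\Gamma$, let $\lambda_{\Gamma/H}$ be the representation on $\ell^2(\Gamma/H)$. Comparison with the free group $F_k$ \cite{Ke} gives
\[\|\lambda_{\Gamma/H}(\mu_S)\|\ge\rho_k:=\frac{\sqrt{2k-1}}{k}.\]
Suppose that $\Gamma$ is Zariski-dense in a semisimple group and $H$ is not. Becker and Breuillard \cite{BB} proved that this norm is then at most $1-\eps$, where $\eps>0$ depends only on $k$ and the dimension. Their constant is derived from the Height Gap theorem \cite{Br1} and is very small. In this paper we ask where between these two bounds the norm really lies.

\subsection{The optimal gap for quasi-regular representations}
Throughout, $\GG$ is a simple Chevalley group over $\QQ$ and $K$ is a field of characteristic zero. We view representations of $\Gamma=\langle S\rangle$ as representations of $F_k$.

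\begin{thm}[optimal spectral gap]\label{main}
Let $f\in\CC[F_k]$ and $\eps>0$. There is a proper closed subvariety $\cZ\subset\GG^k$, defined over $\QQ$, such that
\[\|\lambda_{\Gamma/H}(f)\|\le\|\lambda_{F_k}(f)\|+\eps\]
for every $K$, every $S\in\GG(K)^k\setminus\cZ$, and every subgroup $H\le\Gamma=\langle S\rangle$ that is not Zariski-dense in $\GG$.
\end{thm}

No arithmetic condition is put on $S$, and $\Gamma$ need not be free or discrete. We deduce the theorem from a statement about actions. Write $B_R$ for the ball of radius $R$ in a word metric.

\begin{thm}[uniform amenability of the action]\label{mainA}
For every $\eps>0$ there are $R$ and a proper closed $\QQ$-subvariety $\cZ\subset\GG^k$ with the following property. For $S\notin\cZ$ and $H$ as above, there is a map $p\colon\Gamma/H\to\Prob(B_R(F_k))$ such that $\|s_ip_x-p_{s_ix}\|_1\le\eps$ for all $x$ and $i$.
\end{thm}

\begin{cor}[optimal anti-concentration and expansion]\label{anti}
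For every $\eps>0$ there is a proper closed subvariety $\cZ\subset\GG^k$ such that, for $S\notin\cZ$ and $H$ not Zariski-dense:
\begin{enumerate}
\item $\mu_S^{*n}(gH)\le(\rho_k+\eps)^n$ for all $g\in\Gamma$ and all $n\ge1$;
\item every finite set $A\subset\Gamma/H$ spans at most $(1+\eps)|A|$ edges of the Schreier graph.
\end{enumerate}
\end{cor}

\subsection{The regular representation}
For the action on the variety $\cF$ of complete flags in dimension $d$, part of the same proof applies with no exceptional set.

\begin{thm}\label{flags}
Given $d,k,\eps$, there is $R$ such that for every $K$ and every $S\in\GL_d(K)^k$ there is a map $p\colon\cF(K)\to\Prob(B_R(\Gamma))$ with $\|s_ip_\xi-p_{s_i\xi}\|_1\le\eps$ for all $\xi$ and $i$.
\end{thm}

\begin{cor}[locality of the norm]\label{local}
Fix $d$ and $k$.
\begin{enumerate}
\item For $f\in\CC[F_k]$ and $\eps>0$ there is $R$ such that $\|\lambda_\Gamma(f)\|\le\|\lambda_\Gamma(f)|_{\ell^2(B_R)}\|+\eps$ for all $S\in\GL_d(\CC)^k$.
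\item If $\mu$ is a finitely supported probability measure on $F_k$ and $r\in\RR$, then the set $\{S:\|\lambda_\Gamma(\mu)\|\ge r\}$ is Zariski-closed in $\GL_d(\CC)^k$.
\end{enumerate}
\end{cor}

By Noetherianity the gaps $1-\|\lambda_\Gamma(\mu_S)\|$ form a well-ordered set. That it has a least positive element is the uniform non-amenability of \cite{Br2,BB}, for fixed $k$ and in characteristic zero.

\subsection{Some further remarks}

\subsubsection{Earlier work}
Breuillard, Green, Guralnick and Tao \cite{BGGT} showed that a tuple which is generic over $\QQ$ generates a free group whose non-cyclic subgroups are all Zariski-dense. This gives Theorem \ref{main} off a \emph{countable} union of subvarieties, and Corollary \ref{anti}(1) for $n$ in a bounded range. Our contribution is that one subvariety serves for all word lengths. Guentner, Higson and Weinberger \cite{GHW} proved that each countable linear group is exact. Theorem \ref{flags} is a uniform version of their theorem, of the kind that Ozawa \cite{Oz} introduced and established for a class containing free groups and limit groups. The passage from such uniformity to convergence of norms is also in \cite{Oz}.

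\subsubsection{The exceptional set}
Zariski-density and large girth cannot replace the condition $S\notin\cZ$, since several of the $s_i$ may lie in a proper subgroup. Theorem \ref{flags} also fails for projective space in place of $\cF$. Indeed, Margulis' expanders \cite{Ma} are subgraphs of a Schreier graph of $\SL_2(\ZZ)\ltimes\ZZ^2$ acting on $\QQ^2$.

\subsubsection{What is not proved}
We argue by compactness. Unlike \cite{BB}, we get no effective constants, and we do not treat positive characteristic. We do not know whether Corollary \ref{local}(2) holds for $\sup_H\|\lambda_{\Gamma/H}(\mu)\|$. Our results do not remove the exceptional primes in the expansion theorem of \cite{BB2}.

\subsection{An overview of the proof}
A sequence of counterexamples has as its ultraproduct a reversible Markov chain whose steps are labelled by matrices. We call this a \emph{network}. It carries an equivariant flag, or an equivariant line, over an ultrapower of $\overline\QQ$. We may remove a small proportion of its edges, an operation we call a \emph{cut}.

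The first step is to show that the product of $\ell$ consecutive labels has height $o(\ell)$. With a flag this follows from reversibility. With only a line it is much harder, and genericity enters here. If the exponent were positive, the line would make certain determinants exponentially smaller than expected. We transfer this smallness to a divisorial place or a typical complex place. We then propagate it along a deformation of $S$ until the group plays ping-pong, where a lemma on three flags rules it out.

The second step is to cut a network of sublinear height into subgroups with a smaller trace field. If the entries have bounded height, we cut so that high-order jets at one complex place stay bounded. Siegel's lemma then forces the products to have sublinear degree. What remains is a problem over a function field. There either finitely many valuations matter, and we cut at all of them, or they accumulate. In the latter case a cut at an accumulation point lowers the dimension.

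\subsection{Organisation of the paper}
Section \ref{s2} introduces networks, and Section \ref{s3} studies them at one place. Sections \ref{s4} and \ref{s5} carry out the second step. Section \ref{s6} carries out the first step for generic tuples. The main results are proved in Section \ref{s7}.

\medskip\noindent\emph{Conventions.}
Vectors carry the Hermitian norm at archimedean places and the supremum norm at the others. Measures carry the total variation norm. We write $a\ll b$ for $a\le Cb$. We fix a non-principal ultrafilter $\cU$ on $\mathbb N$ and let $\KK$ be the ultrapower of $\overline\QQ$. The $\KK$-points of a variety carry the $\sigma$-algebra generated by the internal sets.

\section{Networks and cuts}\label{s2}

A \emph{network} $\cN$ labelled in a countable group $\Gamma$ consists of a probability space $(X,m)$, a finite set $I$ with a free involution $i\mapsto\bar\imath$, and for each $i\in I$ a measurable bijection $T_i$ of $X$, a measure $m_i$ and a label $c_i\in\Gamma$. We require
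\[T_{\bar\imath}=T_i^{-1},\qquad c_{\bar\imath}=c_i^{-1},\qquad m_{\bar\imath}=(T_i)_*m_i,\qquad \textstyle\sum_im_i\le m.\]
The associated walk starts from $X_0\sim m$. From $x$ it moves to $T_ix$, reading the label $c_i$, with probability $\frac{dm_i}{dm}(x)$. Otherwise it stays and reads $1$. It is stationary and reversible. We write $w_\ell$ for the product of the first $\ell$ labels, the last one on the left, and $\EE_x$ for expectation given $X_0=x$. A measurable map $\xi$ from $X$ to a $\Gamma$-space is \emph{equivariant} if $\xi(T_ix)=c_i\xi(x)$ off an $m_i$-null set, for each $i$.

Let $M$ be a standard Borel $\Gamma$-space. A \emph{field} in $M$ is a measurable map $p\colon X\to\Prob(M)$. Its \emph{defect} is
\[\Delta(p)=\sum_i\int\|c_ip_x-p_{T_ix}\|\,dm_i(x),\]
and $p$ is \emph{invariant} if $\Delta(p)=0$. We call $\cN$ \emph{$M$-amenable} if $\inf_p\Delta(p)=0$, and \emph{amenable} if this holds for $M=\Gamma$. Amenability does not depend on which countable group containing the labels is used. Taking products of fields shows that an $M$-amenable and $M'$-amenable network is $(M\times M')$-amenable.

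The \emph{cut} defined by $p$ is the network on $(X\times M,m\otimes p)$ with maps $T_i\times c_i$, the same labels, and measures $m_i\otimes(p_x\wedge c_i^{-1}p_{T_ix})$. If $p$ is invariant, the labels read by the walk have the same law as before.

A \emph{gauge} is a measurable map $g\colon X\to\Gamma$ with finite range. It replaces $c_i$ by $g(T_ix)^{-1}c_ig(x)$, after each $m_i$ has been split into finitely many pieces on which this is constant. We discard indices with $m_i=0$. Equivariant maps and invariant fields survive cuts and gauges.

We say that $\cN$ \emph{reduces} to a family of subgroups of $\Gamma$ if, for every $\eps>0$, finitely many gauges and cuts of total defect less than $\eps$ turn it into a finite disjoint union of networks, each labelled in a member of the family.

\begin{lem}\label{cuts}
\begin{enumerate}
\item If the cut defined by $p$ has a field $q'$ in $M'$, then $\cN$ has a field $q$ in $M'$ with $\Delta(q)\le\Delta(q')+\Delta(p)$. Hence $\cN$ is $M'$-amenable if the networks to which it reduces are.
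\item If $M$ is countable and $\cN$ is $M$-amenable, then $\cN$ reduces to the stabilizers of points of $M$.
\item A network labelled in an amenable group is amenable.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), put $q_x=\int q'_{x,\xi}\,dp_x(\xi)$, and compare $c_iq_x$ with $q_{T_ix}$ on the common part of $p_x$ and $c_i^{-1}p_{T_ix}$. For (2), approximate $p$ by a field supported in a fixed finite set, and cut. Choose a base point in each orbit, and let the gauge at $(x,\xi)$ carry the base point to $\xi$. For (3), use constant fields given by F{\o}lner sets.
\end{proof}

The next lemma is the forward-backward martingale argument of Lyons and Zheng; see \cite{NPSS}.

\begin{lem}\label{diff}
Let $b(i,x)$ lie in the unit ball of a Hilbert space, with $b(\bar\imath,T_ix)=-b(i,x)$ and with measurable scalar products along paths. Let $\Sigma_\ell$ be the sum of $b$ over the first $\ell$ steps of the walk. Then $\EE\|\Sigma_\ell\|^2\le4\ell$. If $b$ is real-valued, then $\Sigma_\ell=o(\ell)$ almost surely.
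\end{lem}
\begin{proof}
Let $a(x)=\EE_x\Sigma_1$. Then $Z=\Sigma_\ell-\sum_{j<\ell}a(X_j)$ is a sum of martingale differences, so $\EE\|Z\|^2\le\ell$. The same holds for the corresponding sum $Z'$ along the reversed path. Finally $2\Sigma_\ell=Z-Z'+a(X_0)-a(X_\ell)$. The last assertion follows from the ergodic theorem.
\end{proof}

\section{Local considerations}\label{s3}

Let $K$ be a countable field with a non-trivial absolute value, and let $\cN$ be labelled in $\GL_d(K)$. For a finite set $\Phi\subset K$ put
\[D(\Phi)=\log\max\{1,|f|:f\in\Phi\}.\]
For a matrix $g$, let $D(g)$ be this quantity for the entries of $g$ and $g^{-1}$. We set
\[D_\ell=\tfrac1\ell\,\EE D(w_\ell),\qquad \chi=\lim_\ell D_\ell .\]
In the ultrametric case $D_{2\ell}\le D_\ell\le D_1$.

\subsection{Zero exponent and invariant flags}
Let $\xi$ be a flag over a valued extension of $K$, given by pure wedges $\xi_1,\dots,\xi_d$. Put $\sigma_j(g,\xi)=\log(\|g\xi_j\|/\|\xi_j\|)$. Then $\sigma=(\sigma_j)$ is an additive cocycle. We use the same notation for a single line. Let $L=\max_iD(c_i)$, increased by $1$ in the archimedean case.

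\begin{lem}\label{tri}
For every flag $\xi$ and all integers $\ell,b\ge1$,
\[D(w_\ell)\ll_d(b+\log\ell)L+\Big(\sum_{j\le\ell/b}|\sigma(w_{jb},\xi)|^2\Big)^{1/2}.\]
\end{lem}
\begin{proof}
In orthonormal bases adapted to the flags $w_t\xi$, the steps are triangular matrices. An entry of their product is a sum of at most $(\ell+1)^{O(d)}$ terms. Each term has fewer than $d$ off-diagonal factors, which separate runs of diagonal factors. The logarithm of the modulus of a run is $O(\max_{t\le\ell}|\sigma(w_t,\xi)|)$. The same applies to the inverse. Finally, $\sigma(w_t,\xi)$ changes by $O_d(L)$ at each step.
\end{proof}

Let $\cF^{an}$ be $\cF(\CC)$ in the archimedean case. Otherwise let it be the Berkovich space of $\cF$ over the completed algebraic closure of $K$. It is compact and metrizable. The following is a form of Ledrappier's invariance principle \cite{Le} that does not need $K$ to lie in a local field.

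\begin{prop}\label{IP}
We have $\chi=0$ if and only if $\cN$ has an invariant field in $\cF^{an}$. In particular, the condition $\chi=0$ survives cuts.
\end{prop}
\begin{proof}
An invariant field defines a cut with an equivariant flag. Lemmas \ref{diff} and \ref{tri}, with $b\approx\ell^{2/3}$, give $\EE D(w_\ell)\ll\ell^{2/3}$.

For the converse, put $\phi_g=\sum_{j<d}\sigma_j(g,\cdot)$ and $g^*u=u\circ g+\phi_g$, so that $g^*\phi_h=\phi_{hg}$. Convex combinations $u$ of the $\phi_g$ are potentials of semipositive metrics on the Pl\"ucker line bundle. We use their Monge--Amp\`ere probability measures $\MA(u)$ and their energy $\cE(u)$. Over any complete valued field these have the following properties \cite[\S1]{BJ}.
\begin{enumerate}
\item[(a)] $\MA(g^*u)=g^{-1}\MA(u)$, \ $\cE(g^*u)=\cE(u)+\cE(\phi_g)$, \ and $|\cE(u)|\le\sup|u|$.
\item[(b)] Let $J(u,u')=\cE(u)-\cE(u')+\int(u'-u)\MA(u)$. For $f$ in a dense subspace of $C(\cF^{an})$,
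\[\Big|\int f\,\MA(u)-\int f\,\MA(u')\Big|^2\le C_f\,J(u,u').\]
\end{enumerate}
Here (b) is the Cauchy--Schwarz inequality for the Dirichlet forms that make up $J$. They are non-negative by the local Hodge index theorem \cite{YZ}.

Put $u^\ell_x=\EE_x\phi_{w_\ell}$. Then $u_x^{\ell+1}=\EE_x[w_1^*u^\ell_{X_1}]$. By (a), $g\mapsto\cE(\phi_g)$ is a homomorphism, so $\EE\,\cE(\phi_{w_1})=0$ by reversibility. Hence
\[\sum_{\ell<n}\EE\,J\big(u^{\ell+1}_{X_0},w_1^*u^\ell_{X_1}\big)=\EE\,\cE(u^n_{X_0})\ll1+nD_n=o(n).\]
Consider the fields $p^n_x=\frac1n\sum_{\ell<n}\MA(u_x^\ell)$. By (a) and (b), $\int|\langle c_ip^n_x-p^n_{T_ix},f\rangle|\,dm_i\to0$ for each continuous $f$. Any weak-$*$ limit point of the $p^n$ is therefore invariant.
\end{proof}

\subsection{Cutting to bounded products}

\begin{lem}\label{arch}
Let the labels act linearly on a finite-dimensional complex vector space $W$, and suppose that $\cN$ has an invariant field of complete flags of $W$. Then $\cN$ has fields in $\GL(W)$ of arbitrarily small defect, each supported in a compact set. In each of the corresponding cuts, all the $w_\ell$ lie almost surely in one compact set.
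\end{lem}
\begin{proof}
Fix a flag $\xi_0$, with stabilizer $P$, and a Borel choice of unitary maps $\kappa(\xi)$ with $\kappa(\xi)\xi_0=\xi$. The elements $\kappa(c_i\xi)^{-1}c_i\kappa(\xi)$ lie in a compact subset of the amenable group $P$. Take a compactly supported probability measure $\pi$ on $P$ that is almost invariant under this set. Now average $\kappa(\xi)\pi$ over the given field.
\end{proof}

We topologize the set of valuation rings of $K$ as a closed subset of $\{0,1\}^K$.

\begin{prop}\label{lat}
Let $\cO$ be a valuation ring of $K$ of finite rank. Suppose that $\cO$ is a limit of valuation rings of absolute values at which $\chi=0$. Then $\cN$ is $\GL_d(K)/\GL_d(\cO)$-amenable.
\end{prop}
\begin{proof}
Let $\cM$ be the set of points $\xi$ of the scheme $\cF_K$, each equipped with a valuation ring of its residue field. Such a point is encoded by the relations $|f(\xi)|\le|g(\xi)|$ between Pl\"ucker forms of equal degree. This makes $\cM$ a compact metrizable $\GL_d(K)$-space, fibred over the valuation rings of $K$. By Proposition \ref{IP} and a weak-$*$ limit, $\cN$ has an invariant field in the fibre $\cM_\cO$. We show that this suffices, starting with the case where $\cO$ has rank one.

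\emph{From flags to norms.} Let $(\xi,\cO')\in\cM_\cO$. Reduce $\xi$ modulo the maximal ideal of $K\cO'$, and pass to the rank one coarsening of the image of $\cO'$. This gives a flag over a real-valued extension of $K$, in a Borel and equivariant way. We still call it $\xi$. For $t_1\le\dots\le t_d$ define a norm on $K^d$ by
\[N_{\xi,t}(u)=\max_je^{t_j}\,\frac{\|u\wedge\xi_{j-1}\|}{\|\xi_{j-1}\|}=\max_je^{t_j}|u_j|,\]
where the $u_j$ are coordinates in an orthonormal basis adapted to $\xi$. In such bases $c_i$ is triangular, say with diagonal $(a_j)$. If the gaps $t_{j+1}-t_j$ exceed $2L$, then $c_i$ is an isometry from $N_{\xi,t}$ to $N_{c_i\xi,t'}$, where $t'_j=t_j-\log|a_j|$. Choose $t$ uniformly in a large cube inside this region. We obtain fields of small defect in the Borel space of ultrametric norms on $K^d$ equivalent to the standard one.

\emph{From norms to diagonal norms.} Given $N$, choose in a Borel way an orthogonal family of the largest possible size $r(N)$, and let $W$ be its span. For $t>0$ put
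\[N^t=\max\{N,\ e^t\operatorname{dist}_N(\cdot,W)\}.\]
If $r(N)<d$, pick $u$ with $N(u)<e^t\operatorname{dist}_N(u,W)$. Then $u$ is $N^t$-orthogonal to $W$, so $r(N^t)>r(N)$.

Let $W'$ be another choice. By maximality, no vector of its orthogonal basis is orthogonal to $W$. Thus $\operatorname{dist}(\cdot,W)\le\vartheta N$ on $W'$ for some $\vartheta<1$, and so $\operatorname{dist}(\cdot,W)\le\max\{\operatorname{dist}(\cdot,W'),\vartheta N\}$. By symmetry, $W$ and $W'$ give the same $N^t$ for small $t$. Hence $(gN)^t=g(N^t)$ once $t$ is small in terms of $g$ and $N$. By dominated convergence, pushing a field forward by $N\mapsto N^t$ adds $o(1)$ to its defect as $t\to0$. After $d$ such steps the norms have orthogonal bases.

\emph{From diagonal norms to lattices.} Let $\Lambda=\log|K^*|$. If $\Lambda$ is discrete, take the unit ball. Otherwise we use that the coset relation of $\Lambda$ on $\RR$ is hyperfinite \cite{GJ}. So for $\delta>0$ there are Borel maps $r_n\colon\RR\to(-\delta,0]$ with $r_n(t)\in t+\Lambda$, such that $r_n(t)=r_n(t')$ for large $n$ whenever $t-t'\in\Lambda$. Choose an orthogonal basis $(e_j)$ of $N$. Rescale each $e_j$ so that $\log N(e_j)$ is replaced by its image under $r_n$, and take the $\cO$-span.

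If $e'_j=\sum_ig_{ij}e_i$ is another orthogonal basis, then $|g_{ij}|N(e_i)\le N(e'_j)$. The inequality is strict when the two norms lie in different cosets. So for $\delta$ small, and then $n$ large, both bases give the same lattice. Dominated convergence concludes the rank one case.

\emph{Higher rank.} Let $\cO_1\supset\cO$ have rank one and residue field $K_1$, and let $\overline\cO\subset K_1$ be the image of $\cO$. The three steps above apply to a field in $\cM_\cO$ and reduce $\cN$ to $\GL_d(\cO_1)$. Reduction of $(\xi,\cO')$ modulo the maximal ideal of $\cO_1\cO'$ is a Borel $\GL_d(\cO_1)$-equivariant map $\cM_\cO\to\cM_{\overline\cO}$. By induction on the rank, the new networks are amenable with respect to $\GL_d(K_1)/\GL_d(\overline\cO)=\GL_d(\cO_1)/\GL_d(\cO)$. Now apply Lemma \ref{cuts}(1).
\end{proof}

\section{Function fields}\label{s4}

Let $K$ be finitely generated over $\QQ$, and let $F\subset K$ be a subfield with $n=\operatorname{trdeg}(K/F)\ge1$. We now view $D(\Phi)$ as a function of an absolute value $v$ trivial on $F$. It corresponds to the base-point-free divisor of poles of $\Phi$ on a suitable projective model of $K/F$. Let $\cP$ be the convex cone spanned by these functions; it contains every $D_\ell$. Intersection numbers $P_1\cdots P_n$ are multilinear, non-negative and increasing on $\cP$. If $A=D(x_1,\dots,x_n)$ for a transcendence basis, then $A^n>0$.

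An \emph{adelic measure} is a measure $\nu$ on these absolute values such that each $\log|f|_v$, $f\in K^*$, is integrable with integral zero. We require that not all of these functions vanish almost everywhere. We call a network labelled in $\GL_d(K)$ \emph{degenerate over $F$} if $\chi(v)=0$ almost everywhere for some adelic measure.

We shall take limits of such measures, as in the theory of globally valued fields \cite{BDHS}.

\begin{lem}\label{lim}
For each $j$, let $u_j(f)$, $f\in K^*$, be functions of integral zero on a measure space. Suppose that $\lim_\cU\|u_j(f)\|_1$ is always finite and not always zero. Suppose also that each axiom for the logarithm of an absolute value trivial on $F$ holds up to an error tending to $0$ in $L^1$. Then there is an adelic measure $\nu$ with
\[\int\Psi(\log|f_1|_v,\dots,\log|f_r|_v)\,d\nu=\lim_\cU\int\Psi(u_j(f_1),\dots,u_j(f_r))\]
for all continuous positively homogeneous $\Psi$.
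\end{lem}
\begin{proof}
Enumerate $K^*$ as $(f_i)$. Choose $a_i>0$ with $a_i\|u_j(f_i)\|_1\le2^{-i}$ for $\cU$-most $j$, and replace $u_j(f_i)$ by $0$ for the other $j$. Weight the $j$-th measure by $W_j=\sum_ia_i|u_j(f_i)|$, and push it forward by $(u_j(f_i)/W_j)_i$ to the compact space $\prod_i[-a_i^{-1},a_i^{-1}]$. The weak limit $\nu$ satisfies the formula. The formula shows that the countably many axioms hold $\nu$-almost everywhere.
\end{proof}

\begin{lem}\label{crit}
If $D_\ell^jA^{n-j}\to0$ along the powers of $2$ for some $1\le j\le n$, then $\cN$ is degenerate over $F$.
\end{lem}
\begin{proof}
Take $j$ minimal. On a normal model carrying $D_\ell$ and $A$, give each prime divisor $Z$ the weight $Z\cdot D_\ell^{j-1}A^{n-j}$. The product formula holds, and $P\in\cP$ has integral $P\cdot D_\ell^{j-1}A^{n-j}$, which decreases with $\ell$. By minimality, the integral of $A$ stays bounded below. So Lemma \ref{lim} gives an adelic measure $\nu$. It satisfies $\int\chi\,d\nu\le\int D_\ell\,d\nu\le D_\ell^jA^{n-j}$ for every power $\ell$ of $2$.
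\end{proof}

\begin{prop}\label{ff}
Let $\cN$ be labelled in $\Gamma\le\GL_d(K)$ and degenerate over $F$. Then $\cN$ reduces to subgroups of $\Gamma$ whose traces generate a field of smaller transcendence degree over $\QQ$ than $K$.
\end{prop}
\begin{proof}
We induct on $n$. Let $\nu$ be the given measure. Let $\mathcal S$ be the support of the image of $D_1\nu$ under $v\mapsto\cO_v$. Proposition \ref{lat} applies to every $\cO\in\mathcal S$.

\emph{Case 1: $\mathcal S$ is finite.} Then $\cN$ reduces to subgroups of the group generated by the labels that preserve an $\cO$-lattice for each $\cO\in\mathcal S$. Their traces lie in
\[K_0=\{f\in K:|f|_v\le1\text{ for $\nu$-almost all }v\}.\]
By the product formula, $K_0$ is a field. It is algebraically closed in $K$ and different from $K$, as required.

\emph{Case 2: $\mathcal S$ has an accumulation point $\cO$.} Reduce $\cN$ to stabilizers of $\cO$-lattices, and let $\cN'$ be one of the resulting networks. After a conjugation, its labels lie in $\GL_d(B)$ for a normal finitely generated $F$-algebra $B\subset\cO$ with fraction field $K$. By Proposition \ref{IP}, its functions $D'_\ell$ satisfy $\eta_\ell:=\int D'_\ell\,d\nu\to0$.

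The valuation rings containing $B$ form a clopen neighbourhood of $\cO$, so infinitely many of them lie in $\mathcal S$. Only finitely many of these have a centre of height at most one on $B$, since such a centre must be a pole of an original label. As $B$ has countably many primes, some prime $\mathfrak p$ of height at least two is the centre of a set of positive $\nu$-measure. In particular $n\ge2$. Choose a Noether normalization $F[y_1,\dots,y_n]\subset B$ with $y_1,y_2\in\mathfrak p$. Put $A=D(y_1,\dots,y_n)$, so that $D'_\ell\ll A$, and
\[a=-\int_{\{v\,:\,B\subset\cO_v\}}\log\max(|y_1|_v,|y_2|_v)\,d\nu>0.\]

Let $\eta_\ell<\eps\le1$ and $P=D'_\ell+\eps A$. Constants below are independent of $\ell$ and $\eps$. By asymptotic Riemann--Roch, the space $H^0(tP)=\{f:\log|f|\le tP\}$ has dimension $t^nP^n/n!+o(t^n)$ over $F$. By finiteness of normalization, there are finitely many $b_i\in B$ with $H^0(tP)\subset\sum_ib_iF[y]_{\le Ct}$ for all large $t$. So the image of $H^0(tP)$ in $B/(y_1^r,y_2^r)$ has dimension $O(r^2t^{n-2})$.

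If $P^n>0$, it follows that for large $t$ some non-zero $f\in H^0(tP)$ lies in $(y_1^r,y_2^r)$ with $r\gg t(P^n)^{1/2}$. The product formula for $f$ gives $ra\le t\int P\,d\nu\ll t\eps$. Therefore
\[\eps\,(D'_\ell)^{n-1}A\le P^n\ll\eps^2 .\]
Thus $(D'_\ell)^{n-1}\cdot D(y_n)\to0$. This number is the top self-intersection of $D'_\ell$ over $F(y_n)$. By Lemma \ref{crit}, $\cN'$ is degenerate over $F(y_n)$, and the induction hypothesis applies.
\end{proof}

\section{Heights}\label{s5}

Let $dv$ be the measure on the places of $\overline\QQ$ for which the Weil height is $h(a)=\int\log^+|a|_v\,dv$. Let $K\subset\KK$ be finitely generated, with transcendence basis $x_1,\dots,x_e$. Represent each $f\in\KK$ by a sequence $(f_n)$. Put $h_n=1$ if $\sum_ih(x_{i,n})$ is bounded along $\cU$, and let $h_n$ be this sum otherwise. For a sequence $u=(u_n)$ of functions on places, set
\[\theta(u)=\lim_\cU h_n^{-1}\int u_n\,dv.\]
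In this section $D(\Phi)$ and $\cP$ refer to all places, including the archimedean ones. The functional $\theta$ is finite on $\cP$. We call a network labelled in $\GL_d(K)$ \emph{slow} if $\theta(D_\ell)\to0$.

\begin{lem}\label{slow}
Suppose that $\cN$ has an equivariant line or flag $\xi(x)$ in $\KK^d$. Then we have $\EE\,\theta(|\sigma(w_\ell,\xi(X_0))|)\ll\sqrt\ell$. If $\xi$ is a flag, then $\cN$ is slow.
\end{lem}
\begin{proof}
Let $L_n(v)$ be the quantity $L$ of Section \ref{s3} for the $n$-th coordinates of the labels. Then $\theta(L)<\infty$ and $|\sigma(c_i,\xi)|\ll L$. So $\sigma(c_i,\xi(x))$ is bounded in the ultraproduct of the Hilbert spaces $L^2(dv/(h_nL_n))$. Its scalar products along paths are measurable in $\xi(x)$. By Cauchy--Schwarz, $\theta(|u|)\le\theta(L)^{1/2}\|u\|$. Both claims now follow from Lemma \ref{diff}, the second with the help of Lemma \ref{tri} and $b\approx\ell^{2/3}$.
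\end{proof}

\subsection{Slow networks}

\begin{prop}\label{red}
Let $\cN$ be labelled in $\Gamma\le\GL_d(K)$, and suppose that $\cN$ and all its cuts are slow. If $e=0$, then $\cN$ is amenable. If $e\ge1$, then $\cN$ reduces to subgroups of $\Gamma$ whose trace fields have transcendence degree less than $e$.
\end{prop}
\begin{proof}
We may assume that the labels generate $\Gamma$.

\emph{Number fields.} If $e=0$, then $\chi=0$ at every place. Apply Proposition \ref{lat} at the finitely many finite places where some label is not integral. This reduces $\cN$ to subgroups $H$ that are discrete in $\mathbf G=\prod_{K\to\CC}\GL_d(\CC)$. The resulting networks are $\mathbf G$-amenable by Proposition \ref{IP} and Lemma \ref{arch}. A Borel fundamental domain gives an $H$-equivariant map $\mathbf G\to H$, so they are amenable.

\emph{Unbounded height.} If $h_n\to\infty$, then Lemma \ref{lim} applies to the functions $\log|f_n|_v$ and the measures $dv/h_n$. It shows that $\cN$ is degenerate over $\QQ$, and Proposition \ref{ff} concludes.

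\emph{Bounded height.} Now let $e\ge1$ and $h_n=1$. Choose a ring $B=\ZZ[y_1,\dots,y_N]$ with fraction field $K$ that contains the $x_i$ and the entries of the labels. Let $Y\subset\CC^N$ be its variety. The uniform measures on the Galois conjugates of $(y_{1,n},\dots,y_{N,n})$ are tight. Let $\varpi$ be their limit on $Y$.

For $0\ne f\in B$, the product formula gives $\varpi(f=0)=0$. So almost every point of $Y$ is an embedding $K\to\CC$. Moreover $\int D_\ell\,d\varpi\le\theta(D_\ell)\to0$. By differentiation of measures, we can therefore choose an embedding $z_0$ with
\[\chi(z_0)=0,\qquad\alpha(\delta):=\varpi(U_{\delta/4})\gg\delta^{2N}\quad\text{for small }\delta.\]
Here $U_\delta\subset Y$ is the open polydisc of radius $\delta$ about $z_0$ in the local coordinates $x_1,\dots,x_e$.

Put $A=D(x_1,\dots,x_e)$ and $\deg Q=D(Q)\cdot A^{e-1}$, the intersection being taken over $\QQ$. We claim that, uniformly in $Q\in B$ and small $\delta$,
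\begin{equation}\label{siegel}
\deg Q\ll\alpha(\delta)^{-e-1}\,T,\qquad\text{where }T=1+\theta(D(Q))+\log^+\sup_{U_\delta}|Q|.
\end{equation}
This is an algebraization argument in the style of \cite{CDT}. Write $\alpha=\alpha(\delta)$. For large constants $C_1$ and then $C_2$, set
\[r=\lceil C_2\alpha^{-e-1}\rceil,\qquad a=\lceil rT\rceil,\qquad s=\lceil C_1a/\alpha\rceil.\]
Consider polynomials $\Theta(x,Q)$ of degree less than $a$ in each $x_i$ and less than $r$ in $Q$, with integer coefficients of modulus at most $\exp(a)$. They are bounded by $\exp(O(a))$ on $U_\delta$, and $\theta(D(\Theta))\ll a$.

At least $\exp(ra^{e+1})$ of them have non-negative coefficients. Sort these by their Taylor coefficients of degree less than $s$ in the variable $(x-x(z_0))/\delta$, to precision $\exp(-s)$. There are only $\exp(O(s^{e+1}))$ classes. So the difference $\Theta$ of two of the polynomials satisfies $\log|\Theta|\le O(a)-s$ on $U_{\delta/4}$, by Cauchy's estimates.

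If $\Theta(x,Q)\ne0$ in $K$, the product formula gives $0\le O(a)-\alpha s$, which is false. So $Q$ is a root of a non-zero polynomial whose coefficients lie in $\QQ[x]$ and have degree at most $ea$. If $P_0$ is the leading coefficient, then $D(Q)\le eaA-\log|P_0|$ at the places trivial on $\QQ$. Hence $\deg Q\le ea\,A^e$, which proves \eqref{siegel}.

Take $j=2N(e+1)+1$, and let $W$ be the space of Taylor polynomials of degree less than $j$ at $z_0$ with values in $\CC^d$. A flag in $\CC^d$ determines a complete flag in $W$, equivariantly under $\GL_d(B)$. By Proposition \ref{IP} and Lemma \ref{arch}, there is a cut of arbitrarily small defect in which the Taylor polynomials $P_t$ of the $w_t$, and the matrices $P_t(z_0)^{-1}$, are bounded independently of $t$.

For small $\delta$, the $P_t^{\pm1}$ are then bounded on $U_\delta$. If $w_{t+1}=cw_t$, then $P_{t+1}^{-1}cP_t=1+O(\delta^j)$ there. Multiplying these, we get $\log\sup_{U_\delta}\|w_\ell^{\pm1}\|\ll1+\delta^j\ell$. Since the cut is slow, \eqref{siegel} gives, for the cut,
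\[\limsup_\ell D_\ell\cdot A^{e-1}\ll\delta^{j-2N(e+1)}=\delta.\]
Let $\delta\to0$. By Lemma \ref{crit} the cut is degenerate over $\QQ$, and Proposition \ref{ff} concludes.
\end{proof}

\subsection{Passing to divisorial places}
An absolute value of $K$ is \emph{divisorial} if it is defined by a prime divisor on a normal projective model of $K$ over $\ZZ$. Let $Y$ be a smooth model of $K$ over $\QQ$. The next lemma adapts a variational argument from the theory of globally valued fields; compare \cite{Sz}.

\begin{lem}\label{div}
Let $A\in\cP$ and $\eps>0$. There is a measure $\mu$, the sum of finitely many atoms at divisorial places and of an absolutely continuous measure on $Y(\CC)$, such that $\int A\,d\mu<\infty$ and
\[\theta(P-P')\le\int(P-P')\,d\mu+\eps\qquad\text{for all }P'\le P\le A\text{ in }\cP.\]
\end{lem}
\begin{proof}
This is clear if $e=0$. Otherwise we use arithmetic $\RR$-divisors with continuous Green functions on the projective models of $K$ over $\ZZ$ \cite{Mo,Ik}. Elements of $\cP$ are nef. We enlarge $A$ so that $A^{e+1}>0$. Limits of normalized heights extend $\theta$ to all arithmetic divisors. The extension is non-negative on effective divisors and zero on principal ones. Two theorems are needed.
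\begin{itemize}
\item Yuan's inequality \cite{Y1}: $\vol(P-Q)\ge P^{e+1}-(e+1)P^eQ$ for nef $P$ and $Q$.
\item Arithmetic Fujita approximation \cite{Ch,Y2}: on a higher model, a big divisor dominates an ample divisor with smooth metric and arbitrarily close volume.
\end{itemize}

Put $\theta'(M)=\theta(M)+A^eM$. Let $a$ be the infimum of $\theta'(M)\vol(M)^{-1/(e+1)}$ over all big $M$. Given $0<\eta<1$, choose an ample $M$ with $M^{e+1}=1$ and $\theta'(M)\le a+\eta$. As $A^eM\le a+1$, Yuan's inequality shows that $CA-M$ is big for some $C$ independent of $\eta$. So all intersection numbers of $M$, $P$ and $P'$ are uniformly bounded.

Let $E=P-P'$. Applying Yuan's inequality to $M+tP'$ and $tP$ gives
\[\vol(M-tE)\ge1-(e+1)t\,M^eE-O(t^2).\]
By the definition of $a$, for small $t$ we get $a+\eta-t\theta'(E)\ge a(1-tM^eE-O(t^2))$. With $t=\sqrt\eta$ this yields
\[\theta(E)\le\theta'(E)\le a\,M^eE+O(\sqrt\eta).\]
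Finally, $M^eE$ is the integral of $E$ against the curvature measure of $M$, plus the sum of the multiplicities of $E$ along the prime divisors of the model of $M$, weighted by their heights. Only the finitely many divisors where $A>0$ contribute.
\end{proof}

\section{Generic tuples}\label{s6}

Let $\cV$ be a finite set of non-trivial irreducible representations of $\GG$ that contains those occurring in the exterior algebra of $\fg=\operatorname{Lie}\GG$. Let $\cN$ be labelled in $F_k$. Let $\Omega$ be a complete, separable, algebraically closed valued field of characteristic zero. A tuple $S\in\GG(\Omega)^k$ turns the labels into matrices.

\subsection{A dichotomy}
Let $V\in\cV$ have dimension $n_V$. By Kingman's theorem, $\frac1\ell\log\|w_\ell\|_V$ converges almost surely to a function $\gamma_V(X_0)$. Put $\gamma=\gamma_{\fg}$. The morphism $\GG\to\operatorname{End}V$ is finite, so $c\gamma\le\gamma_V\le c^{-1}\gamma$ for a constant $c=c(\cV)>0$.

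Run $q$ independent walks from $x$. Stack their products $w^{(1)}_\ell,\dots,w_\ell^{(q)}$ into a $qn_V\times n_V$ matrix, and let $\Phi_{q,\ell}$ be the set of its maximal minors. Put
\[\psi_{V,q,\ell}(x)=\tfrac1\ell\,\EE_xD(\Phi_{q,\ell}),\qquad\psi_V=\sup_q\limsup_\ell\psi_{V,q,\ell}\le n_V\gamma_V.\]
Let $\Xi_{q,\ell}$ be the set of entries of the stacked matrix. For any line $z$ in $V$, Cramer's rule gives
\begin{equation}\label{cramer}
D(\Phi_{q,\ell})\le(n_V-1)D(\Xi_{q,\ell})+\sum_j|\sigma(w^{(j)}_\ell,z)|+O(1),
\end{equation}
where the last term appears only at archimedean places.

\begin{lem}\label{dich}
There is an invariant set $X_{\rm bad}\subset X$ with the following properties, up to null sets.
\begin{enumerate}
\item Outside $X_{\rm bad}$, we have $\sup_q\liminf_\ell\psi_{V,q,\ell}=n_V\gamma_V$ for all $V\in\cV$.
\item On $X_{\rm bad}$ we have $\gamma>0$. It is a finite union of invariant sets, each carrying an equivariant line in some $V\in\cV$. On such a set, $\psi_V\le(n_V-1)\gamma_V$.
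\end{enumerate}
\end{lem}
\begin{proof}
The equality in (1) is trivial where $\gamma=0$, so assume $\gamma>0$. We follow \cite{Ra,FK}. The exponents of the singular values of $w_\ell$ on $V$ converge, and their limits are not all equal. Let $E_\ell\subset V$ be spanned by the singular directions whose limit exponent is less than $\gamma_V$. Then
\[\|w_\ell u\|\ge \exp(\gamma_V\ell-o(\ell))\operatorname{dist}(u,E_\ell).\]
Since the labels are bounded, the distance from $E_\ell$ to $E_{\ell+1}$ is exponentially small. So $E_\ell$ converges to a proper subspace $E$. For the same reason, the first label carries $E$ to the corresponding subspace for the shifted path.

Let $W(x)$ be the space of vectors lying in $E$ for almost every path from $x$. Almost surely it is the intersection of a sequence of independent copies of $E$, since these intersections stabilize. We have $c_iW(x)\subset W(T_ix)$, and equality follows by reversing the edge. If $W(x)=0$, then finitely many copies of $E$ meet trivially. The displayed bound then shows that all singular values of the stacked matrix have exponent $\gamma_V$, which gives the equality in (1) for $V$.

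Let $X_{\rm bad}$ be the set where $\gamma>0$ and $W(x)\ne0$ for some $V$. The Lie algebra $\fl(x)$ of the stabilizer of $W(x)$ is equivariant and proper. We claim that it is non-zero. The $\GG(\Omega)$-orbits in the Grassmannian are locally closed, so they admit a Borel transversal \cite{Bu}. Write measurably $W(x)=g(x)W_0(x)$ with $W_0(x)$ in the transversal. Then $g(X_\ell)^{-1}w_\ell g(X_0)$ stabilizes $W_0(X_0)$. If this stabilizer were finite, $\|w_\ell\|$ would be tight, contradicting $\gamma>0$.

So $\fl(x)$ is not an ideal. Its top exterior power therefore projects to an equivariant line in some non-trivial irreducible summand of $\Lambda^*\fg$. The bound in (2) follows from \eqref{cramer} and Lemma \ref{diff}.
\end{proof}

We call $S$ \emph{good} if $X_{\rm bad}$ is null.

\subsection{Ping-pong with three flags}
Fix a principal homomorphism $\SL_2\to\GG$. Let $u(\tau)$ be the image of the upper unipotent group, $F_0$ the Borel subgroup containing it, and $h$ the diagonal cocharacter. The non-negative and the positive weight spaces of $h$ span $F_0$-stable subspaces of $V$. By conjugation we obtain $V_{\ge0}(F)$ and $V_{>0}(F)$ for every Borel subgroup $F$.

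If $F$ and $F'$ are opposite, then $V_{>0}(F)\cap V_{\ge0}(F')=0$. Moreover $V_{\ge0}(F)\cap V_{\ge0}(F')$ is the fixed space of the conjugate $h_{FF'}$ of $h$ that lies in $F\cap F'$ and is dominant for $F$.

\begin{lem}\label{three}
For $V\in\cV$ and a Zariski-generic triple, $V_{\ge0}(F_1)\cap V_{\ge0}(F_2)\cap V_{\ge0}(F_3)=0$.
\end{lem}
\begin{proof}
The condition is open. So it suffices to show that the group $\mathbb L$ generated by $h_{12},h_{13},h_{23}$ is $\GG$ for a very general complex triple.

A parabolic subgroup containing $\mathbb L$ contains the torus $F_1\cap F_2$. Its Lie algebra contains $dh_{13}-dh_{12}$, which is a generic element of the nilradical of $F_1$. So it contains $F_1$, and likewise $F_2$, and it equals $\GG$. By the Borel--Tits theorem, $\mathbb L$ is reductive.

Let $N,r$ be the number of positive roots and the rank of $\GG$, and let $N',r'$ be those of $\mathbb L$. Connected reductive subgroups, and their cocharacters, fall into countably many conjugacy classes. Each $F_i$ is determined by a cocharacter of $\mathbb L$ and contains a Borel subgroup of $\mathbb L$. So each class accounts for a family of triples of dimension at most
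\[\dim\GG-\dim\mathbb L+3N'=3N-(N-r)+(N'-r').\]
It remains to show that $N'-r'<N-r$ when $\mathbb L\neq\GG$.

Grade $\fl=\operatorname{Lie}\mathbb L$ and $\fg$ by $h_{12}/2$. Roots of $\fl$ of degree one are simple, so $\dim\fl_1\le r'$ and
\[N'-r'\le\sum_{j\ge2}\dim\fl_j\le\sum_{j\ge2}\dim\fg_j=N-r.\]
Suppose that equality holds. Then $\fl$ has $r'$ simple roots, all of degree one, and $\fl_j=\fg_j$ for $j\ge2$. Counting edges of Dynkin diagrams gives $r-1=\dim\fl_2\le r'-1$. So $r'=r$ and $\fl=\fg$.
\end{proof}

Given $S$ and $a_1,\dots,a_k\in\GG(\Omega)$, we deform $S$ to the tuple $S(\tau)$ with
\[s_i(\tau)=s_i\,a_iu(\tau)a_i^{-1}.\]
To the letter $s_i$ we attach $F_{s_i}=a_i\cdot F_0$, and to $s_i^{-1}$ we attach $F_{s_i^{-1}}=s_ia_i\cdot F_0$. We say that $(S,a)$ is in \emph{general position} if these $2k$ Borel subgroups are pairwise opposite and any three satisfy Lemma \ref{three} for all $V\in\cV$. This is a non-empty Zariski-open condition.

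\begin{lem}\label{pp}
If $(S,a)$ is in general position, then $S(\tau)$ is good for every $\tau$ of large enough absolute value, in any valued extension of $\Omega$.
\end{lem}
\begin{proof}
In $\SL_2$ we have
\[\begin{pmatrix}1&\tau\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\\tau^{-1}&1\end{pmatrix}\begin{pmatrix}0&\tau\\-\tau^{-1}&0\end{pmatrix}\begin{pmatrix}1&0\\\tau^{-1}&1\end{pmatrix}.\]
Fix a small $\delta>0$. For a letter $s$, let $C_s=\{z\in V:\operatorname{dist}(z,V_{\ge0}(F_s))\ge\delta\|z\|\}$. The identity shows that, for large $|\tau|$, the map $s(\tau)$ at least doubles norms on $C_s$ and sends $C_s$ projectively close to $V_{>0}(F_{s^{-1}})$. So it maps $C_s$ into $C_{s'}$ for all $s'\ne s^{-1}$. Hence $\|wz\|\ge2^{|w|}\|z\|$ if $z\in C_s$ and $w$ is a reduced word with rightmost letter $s$. By Lemma \ref{three}, any three of the cones $C_s$ cover $V$.

Suppose that $X_{\rm bad}$ is not null, and restrict to a part of it carrying an equivariant line $z(x)$. As $\gamma>0$, the word length $|w_\ell|$ grows linearly. So $w_\ell$ converges to an end of the Cayley tree of $F_k$ and stays within $o(\ell)$ of the ray to that end. The support of the law of this end is equivariant, by reversal of edges.

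If the support had at most two points, the uniform measure on it would be an invariant field. Lemma \ref{diff} would then make the Busemann function of each of these points $o(\ell)$ along the walk. This contradicts the linear growth.

So there is a vertex $g$ from which three different directions contain the limit with positive probability. One of the three corresponding cones contains $gz(x)$. Hence $\sigma(w_\ell,z(x))$ grows linearly with positive probability, contradicting Lemma \ref{diff}.
\end{proof}

\subsection{Propagation}

\begin{prop}\label{prop}
\begin{enumerate}
\item Lebesgue-almost every $S\in\GG(\CC)^k$ is good.
\item Let $\Omega$ be ultrametric and let $(S,a)$ be in general position. For every $r>0$, the tuple $S(\tau)$ is good for the Gauss absolute value of radius $r$ on $\Omega(\tau)$.
\end{enumerate}
\end{prop}
\begin{proof}
(2) The entries and minors above are polynomials in $\tau$ of degree $O(\ell)$, uniformly in $q$. So $\gamma_V$ and $\psi_V$ are non-decreasing and $C$-Lipschitz in $\log r$. Suppose that at some radius $X_{\rm bad}$ contains a non-null invariant set $X'$ on which $\gamma\ge c_0>0$. Each $x\in X'$ satisfies $\psi_V\le n_V\gamma_V-cc_0$ for some $V$. If we increase $\log r$ by $cc_0/2C$, we still have $\psi_V<n_V\gamma_V$. By Lemma \ref{dich}, $X'$ is again contained in $X_{\rm bad}$. Repeating this, we contradict Lemma \ref{pp}.

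(1) Fix $(S,a)$ in general position and a typical $x$. As functions of $\tau\in\CC$, the $\gamma_V$ and $\psi_V$ agree almost everywhere with locally bounded subharmonic functions. So they lie in $W^{1,2}_{\rm loc}$. Put
\[\beta=\max_V(n_V\gamma_V-\psi_V),\qquad f=\min(\gamma,\beta/c).\]
By Lemma \ref{dich}, almost everywhere either $\beta=0$ or $\beta\ge c\gamma>0$. Thus $f=\gamma$ and $\nabla f=\nabla\gamma$ almost everywhere on $\{f>0\}$.

Let $\varphi\ge0$ be smooth with compact support. Testing the subharmonicity of $\gamma$ against $\varphi\min(f/\eps,1)$ gives
\[\int\min(f/\eps,1)\,\nabla f\cdot\nabla\varphi\le-\frac1\eps\int_{\{0<f<\eps\}}\varphi|\nabla f|^2\le0.\]
Letting $\eps\to0$, we see that $f$ is subharmonic. It is non-negative, and it vanishes for large $|\tau|$ by Lemma \ref{pp}. So $f=0$, and $S(\tau)$ is good for almost all $\tau$. Since $S\mapsto S(\tau)$ is a translation, Fubini's theorem concludes.
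\end{proof}

\begin{prop}\label{line}
Let $S\in\GG(\KK)^k$ be generic over $\QQ$. Suppose that $\cN$ has an equivariant line in $V(\KK)$, where $V\in\cV$. Suppose also that, in some basis of $V$ algebraic over $\QQ(S)$, the labels have entries in a finitely generated field $K$ algebraic over a subfield of $\QQ(S)$. Then $\cN$ is slow over $K$.
\end{prop}
\begin{proof}
Write $n=n_V$ and work in the given basis, which does not affect $\gamma_V$ or the limits of $\psi_{V,q,\ell}$. Consider the function
\[E_{q,\ell}=\tfrac1\ell\,\EE\big[nD(\Xi_{q,\ell})+D(n!)\big]-\tfrac1\ell\,\EE D(\Phi_{q,\ell})\]
on the places of $K$. It has the form $P-P'$ with $P'\le P\le A$ in $\cP$, where $A$ is independent of $q$ and $\ell$. By \eqref{cramer} and Lemma \ref{slow}, and since the labels have determinant one,
\begin{equation}\label{lower}
\theta(D_\ell)\ll\theta(E_{q,\ell})+O_q(\ell^{-1/2}).
\end{equation}

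We claim that $\limsup_\ell E_{q,\ell}(v)\to0$ as $q\to\infty$, for almost every complex place $v$ and every divisorial place $v$ of $K$. By Lemma \ref{dich}(1) and Fatou's lemma, it suffices to realize the labels at $v$, up to conjugation, by a good tuple. Let $K'$ be a finite extension of $\QQ(S)$ containing $K$ and the coordinates of the basis. Choose models $Y'$ of $K'$ and $Y$ of $K$ with an \'etale map $Y'\to\GG^k$ and a smooth dominant map $Y'\to Y$.

By Proposition \ref{prop}(1), almost every point of $Y(\CC)$ has a preimage in $Y'(\CC)$ whose tuple is good. This settles the complex places.

Let $v$ be divisorial. Extend it to $K'(a)$, where $a\in\GG^k$ is generic over $K'$, and let $\Omega$ be the completed algebraic closure. Then $(S,a)$ is in general position. Give $\Omega(\tau)$ a Gauss absolute value of small radius. By the inverse function theorem, $S(\tau)$ lifts to a point of $Y'$ as close as we like to the given one. Its image in $Y$ then has the same centre on the model defining $v$, namely the generic point of a prime divisor. It also gives the same absolute value to a local equation of that divisor. So it induces $v$ on $K$. As $S(\tau)$ is good by Proposition \ref{prop}(2), the claim follows.

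Lemma \ref{div} and dominated convergence now give $\inf_q\limsup_\ell\theta(E_{q,\ell})=0$. With \eqref{lower}, this shows that $\theta(D_\ell)\to0$.
\end{proof}

\section{Proof of the main results}\label{s7}

We first choose $\cV$ so that every subgroup that is not Zariski-dense fixes a line in some $V\in\cV$; compare \cite{BB}. If its closure has positive dimension, use the top exterior power of its Lie algebra. A finite subgroup is reducible on a fixed irreducible representation of large dimension, by Jordan's theorem, and we use the exterior powers of that representation.

In particular, non-density of a pair is a closed condition defined over $\QQ$. So by \cite{BGGT}, a generic tuple generates a free group whose non-cyclic subgroups are Zariski-dense.

\begin{prop}\label{amen}
Let $\cN$ be a network labelled in $\Gamma$. It is amenable in each of the following cases.
\begin{enumerate}
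\item $\Gamma\le\GL_d(\KK)$, and $\cN$ has an equivariant flag in $\KK^d$.
\item $\Gamma$ is generated by a generic $S\in\GG(\KK)^k$, and $\cN$ has an equivariant line in $V(\KK)$ for some $V\in\cV$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $H$ be generated by the labels. We induct on the transcendence degree of its trace field on $\KK^d$, respectively on $V$. Let $\pi$ be the semisimplification of this representation. It can be written over a finite extension $K$ of the trace field, and its kernel is amenable.

In case (1), the flag induces flags on the composition factors, and so an equivariant flag for $\pi$. In case (2) we may assume that $H$ is not cyclic, and then $\pi$ is $V$ itself. By Lemma \ref{slow} or Proposition \ref{line}, the network with labels $\pi(c_i)$ and all its cuts are slow.

Apply Proposition \ref{red}. If $K$ is a number field, $\cN$ reduces to $\ker\pi$. Otherwise it reduces to subgroups of $H$ whose trace fields have smaller transcendence degree, and the resulting networks still carry a flag or a line. In both cases Lemma \ref{cuts} concludes.
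\end{proof}

\begin{proof}[Proof of Theorems \ref{mainA} and \ref{flags}]
Let $Z=\cF$ for Theorem \ref{flags}. For Theorem \ref{mainA}, each $\Gamma/H$ maps equivariantly to some $\PP(V)$ with $V\in\cV$. So it suffices to construct $p$ on each $Z=\PP(V)$.

Suppose that this fails for some $\eps$. Then for each $n$ there is a tuple $S_n$ admitting no such $p$ with $R=n$. In the setting of Theorem \ref{mainA}, we enumerate the proper closed $\QQ$-subvarieties of $\GG^k$ and take $S_n$ outside the first $n$ of them.

By compactness, the constraints at finitely many points are already incompatible. The minimax theorem gives a finitely supported probability measure $\omega_n$ on $Z$ such that
\begin{equation}\label{fail}
\sum_i\int\|s_{i}p_x-p_{s_{i}x}\|_1\,d\omega_n(x)\ge\eps\qquad\text{for all }p\colon Z\to\Prob(B_n).
\end{equation}
This depends on finitely many equations and inequations. By the Nullstellensatz, we may assume that all the data are defined over $\overline\QQ$.

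Let $S$ be the ultraproduct of the $S_n$; it is generic in the setting of Theorem \ref{mainA}. Let $\omega$ be the Loeb measure on $X=Z(\KK)$ defined by the $\omega_n$. Define a network by letting $T_i$ be the action of $s_i$, with $c_i=s_i$, $m_i=\omega/2k$, $m_{\bar\imath}=(s_i)_*\omega/2k$, and $m$ the sum of these $2k$ measures. The identity map of $X$ is equivariant, so this network is amenable by Proposition \ref{amen}.

Take a field of small defect. Approximate it in $L^1(m)$ by one that is constant on the parts of a finite internal partition and has finitely supported values. These values lie in a ball of some fixed radius. For $\cU$-most $n$, the $n$-th coordinate of this field contradicts \eqref{fail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{anti}]
Take $p$ from Theorem \ref{mainA}, with $\eta$ in place of $\eps$, and let $\pi=\lambda_{\Gamma/H}$. The isometry $U\colon\delta_x\mapsto\sqrt{p_x}\otimes\delta_x$ satisfies
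\[\|U\pi(s_i)-(\lambda_{F_k}\otimes\pi)(s_i)U\|\le\sqrt\eta .\]
The representation $\lambda_{F_k}\otimes\pi$ is a multiple of $\lambda_{F_k}$. Hence $\|\pi(f)\|\le\|\lambda_{F_k}(f)\|+O_f(\sqrt\eta)$. This proves the theorem, and part (1) of the corollary follows on taking matrix coefficients.

For part (2), let $e(A)$ be the number of edges spanned by $A$. For each $t>0$, the set $\{(g,x)\in F_k\times A:p_x(g)>t\}$ spans a forest for the diagonal action. So it has at most as many edges as vertices. Integrating over $t$ gives $(1-\eta/2)\,e(A)\le|A|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
(1) Pull the map of Theorem \ref{flags} back to $\Gamma$ along an orbit, and define $U$ as above. The change of variables $(g,x)\mapsto(g,g^{-1}x)$ turns $\lambda_\Gamma\otimes\lambda_\Gamma$ into $\lambda_\Gamma\otimes1$. It keeps the range of $U$ inside $\ell^2(B_R)\otimes\ell^2(\Gamma)$, which gives the inequality. Consequently $\|\lambda_\Gamma(f)\|$ is determined within $\eps$ by the relations of bounded length.

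(2) Let $Y$ be an irreducible component of the $\QQ$-Zariski closure of the set in question. Choose points $S_n\in Y$ of the set that eventually leave every proper closed $\QQ$-subvariety of $Y$. A given word is a relation for $S_n$, for all large $n$, exactly when it is a relation for a generic point $S$ of $Y$. Otherwise it is eventually not a relation. By (1), $S$ belongs to the set. Every point of $Y$ generates a quotient of $\langle S\rangle$, and passing to a quotient cannot decrease $\|\lambda_\Gamma(\mu)\|$. So $Y$ is contained in the set.
\end{proof}

\end{document}
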